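\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\ob}[1]{\mathcal{#1}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\hU}{\widehat{U}}
\newcommand{\tS}{\widetilde{S}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\diam}{diam}

\title{Witt classes of sheaves and the Quinn index\\ of generalised 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper shows that Quinn's local index is equal to $1$ for every
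connected three-dimensional ENR homology manifold $X$, with no hypothesis
on the singular set. Consequently $X\times\rr$ has a resolution,
$X\times\rr^2$ is a topological manifold, and the exotic indices realised
by Bryant, Ferry, Mio and Weinberger do not occur in dimension three. We
read off the index from the Witt class of the constant sheaf. The
calculation is made on an acyclic covering space of an open subset of
$X$, whose deck group we prove contains a closed surface group.

MSC: 57P05, 57P10, 57R67, 19G99, 20J05.

Keywords: homology manifolds, resolution obstruction, Witt groups,
self-dual sheaves, locally indicable groups.
\end{abstract}

\section{Introduction}

This paper concerns the local structure of generalised $3$-manifolds, that
is, of Euclidean neighbourhood retracts (ENRs) with the local homology of
$\rr^3$. Quinn attached to each connected generalised manifold $X$ an
integer $I(X)\in 1+8\zz$. It is $1$ for manifolds, but in dimensions six
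and above it takes every value in $1+8\zz$. We prove that
\[
I(X)=1\quad\text{for every connected generalised $3$-manifold $X$}
\]
(Theorem \ref{main}). The singular set may be the whole of $X$. It follows
that a space $X$ is a generalised $3$-manifold if, and only if,
$X\times\rr^2$ is a topological $5$-manifold (Corollary \ref{factor}).

The method comes from Woolf's paper \cite{woolf}, in which self-dual
complexes of sheaves, taken up to Witt equivalence, serve as cycles that
can be pushed forward and deformed. We replace a generalised manifold by
the Witt class of its constant sheaf. The advantage is that a sheaf can be
split into summands, and a summand extended over a sphere at infinity,
even when there is no corresponding construction with ENRs. We begin with
some background.

\subsection*{Generalised manifolds and resolutions}

A \emph{resolution} of a generalised $n$-manifold $X$ is a proper
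cell-like map from a topological $n$-manifold onto $X$. Cannon's programme
for recognising manifolds \cite{cannon} had two parts: to find a
resolution and, under a general position hypothesis, to approximate it by
homeomorphisms. Edwards \cite{edwards} carried out the second part in high
dimensions. For the first, Quinn \cite{quinn83,quinn87} showed that when
$n\geq4$ a resolution exists precisely when $I(X)=1$. Bryant, Ferry, Mio
and Weinberger \cite{bfmw} then realised every index in every dimension
$n\geq 6$. Generalised manifolds of dimension at most two are manifolds,
so three is the first dimension in which an exotic index might appear.

Work in dimension three has proceeded by restricting the singularities.
Thickstun constructed resolutions when the singular set has dimension zero
\cite{th1}, and later when it has general position dimension one
\cite{th2}, assuming the Poincar\'e conjecture, now a theorem; see also
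\cite{dt}. Such spaces contain Euclidean open sets, so their index is $1$
from the outset. To our knowledge it has remained open whether an
arbitrary generalised $3$-manifold has index $1$ or, equivalently, whether
its product with some Euclidean space is a manifold. This is the question
we answer. We do not prove the stronger conjecture that $X$ itself has a
resolution.

\subsection*{Survey of results}

If $X$ contained a bicollared surface there would be nothing to prove. We
find a homological substitute for one, and show that Witt groups of
sheaves cannot tell the difference.

In \S\ref{witt} we recall the Witt groups of perfect complexes and show
that Quinn's index factorises through them. We also prove that a self-dual
complex on $\rr^n$ whose cohomology dies out near the sphere at infinity
has zero Witt class.

In \S\ref{covers} we remove a circle from a suitable open subset of $X$.
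The resulting space $U$ has $H_2(U)\neq0$, and has an acyclic regular
cover $\hU$ whose deck group $\Lambda$ is locally indicable.

In \S\ref{surfaces} we show that finitely generated subgroups of $\Lambda$
are of type $FP$. Studying the ends of the corresponding covers of $U$ we
find a closed surface group $\pi_1S\subset\Lambda$, and an equivariant
proper map $f:\hU\to\tS\times\rr$ of degree one.

In \S\ref{index} we split the pushforward of the constant sheaf along $f$
into a constant sheaf and a self-dual kernel. For a suitable
identification of $\tS\times\rr$ with $\rr^3$ the kernel dies out at
infinity, and the theorem follows.

\subsection*{Connections with other work}

From \cite{woolf} we use the Witt groups of perfect complexes, their
functoriality and their homotopy invariance. Excision is not needed. The
idea of passing from self-dual sheaves to controlled Poincar\'e complexes
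is due to Cappell, Shaneson and Weinberger \cite{csw}; see also Ranicki
and Weiss \cite{rw}. Witt groups of sheaves have recently been applied to
another problem in wild topology, the Hilbert--Smith conjecture
\cite{hs}. We use no results from that preprint.

The closest computations of Quinn's index are those of Bartels, L\"uck and
Weinberger \cite{blw} and of Ferry, L\"uck and Weinberger \cite{flw}. They
treat aspherical spaces whose fundamental group is hyperbolic with
boundary a sphere, and compare the index with that of the boundary. We
borrow the idea of working at infinity. Here, however, no group is given
in advance, and the cover we construct is only acyclic.

The acyclic cover is obtained by Adams's argument for $2$-complexes
\cite{adams}. The use of a division ring to prove a finiteness property is
taken from Jaikin-Zapirain and Linton \cite{jl}, and rests on a theorem of
Jaikin-Zapirain and L\'opez-\'Alvarez \cite{jla}. That such finiteness
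should produce peripheral surface groups is an insight of Kapovich and
Kleiner \cite{kk}. Their theorem concerns simplicial actions on coarse
Poincar\'e duality spaces. Our cover does not come with the uniformity
this requires, so we argue directly, in the spirit of Brown's finiteness
criteria \cite{brown75}.

\section{Witt groups of sheaves and the local index}
\label{witt}

\subsection{Generalised manifolds}

A \emph{generalised $n$-manifold} is an ENR $N$ with
$H_*(N,N-x;\zz)\cong H_*(\rr^n,\rr^n-0;\zz)$ for all $x\in N$. Its open
subsets and connected covering spaces are again generalised $n$-manifolds.
We use the following standard facts, for which see
\cite[Chapter V]{bredon}. The space $N$ is locally orientable. If it is
oriented then for any local system $A$ there is an isomorphism
\begin{equation}
\label{pd}
H^j_c(N;A)\cong H_{n-j}(N;A),
\end{equation}
natural in $A$ and for open inclusions. Similarly $H^j(N;A)$ is locally
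finite homology in degree $n-j$. If $N$ is connected and non-compact then
locally finite $0$-cycles can be pushed to infinity, and so
\begin{equation}
\label{top}
H^j(N;A)=0\quad\text{for } j\geq n.
\end{equation}
When $n=3$ and $Z\subset N$ is closed, (\ref{pd}) gives exact sequences
\begin{equation}
\label{alex}
\begin{gathered}
H^0_c(N)\to H^0_c(Z)\to H_2(N-Z)\to H_2(N),\\
H^2_c(Z)\to H_0(N-Z)\to H_0(N)
\end{gathered}
\end{equation}
with any constant coefficients. By the second, a point, a circle or a
properly embedded line cannot disconnect $N$.

\subsection{Perfect complexes}

Complexes of sheaves will have rational coefficients and will be defined
on ENRs. We write $\Sigma$ for the shift and $D$ for Verdier duality. A
bounded complex $\ob E$ on $Y$ is \emph{perfect} if each open
neighbourhood $O$ of each point contains a smaller one $O'$ for which
\[
H^*_c(O';\ob E)\to H^*_c(O;\ob E)
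\]
has finite rank. The usual Mayer--Vietoris argument, by descending
induction on degree, then shows that this map has finite rank whenever
$O'$ is relatively compact in $O$; cf.\ \cite[\S II.17]{bredon}. Perfect
complexes form a triangulated category with duality, and are preserved by
proper pushforward \cite[\S3.1]{woolf}. Clearly a summand of a perfect
complex is perfect.

A perfect complex is \emph{self-dual of dimension $n$} if it is equipped
with a symmetric isomorphism $\ob E\to\Sigma^{-n}D\ob E$. Let $W_n(Y)$ be
the Witt group of such complexes in the sense of Balmer \cite{balmer}. We
impose no condition on supports, so classes can be restricted to open
subsets.

\begin{theorem}[{Woolf \cite[\S\S3.2--3.3]{woolf}}]
\label{htpy}
Derived pushforward makes $W_n$ a functor for proper maps. Homotopic maps
between compact spaces induce the same homomorphism.
\end{theorem}

\begin{example}
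Let $N$ be an oriented generalised $n$-manifold. The constant sheaf
$\qq_N$ is perfect because $N$ is locally contractible. The orientation
identifies the dualising complex with $\Sigma^n\qq_N$, so multiplication
makes $\qq_N$ self-dual of dimension $n$. We denote its class by
$[N]_W\in W_n(N)$.
\end{example}

\subsection{The bounded signature}
\label{bounded}

Let $\mathbb B$ be the category of rational vector spaces with a
decomposition $M=\bigoplus_{a\in\zz^n}M_a$. Its morphisms are the
\emph{bounded} linear maps, those for which there is an $r$ such that each
$M_a$ is sent into $\bigoplus_{|b-a|\leq r}M'_b$. Set
$M^*=\bigoplus_a M_a^*$. Call $M$ \emph{locally finite} if each $M_a$ is
finite-dimensional. Call a complex of finite length in $\mathbb B$
\emph{dominated} if it is a homotopy retract of a locally finite one.

The homotopy category of dominated complexes is a triangulated category
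with duality. Since $2$ is invertible, its Witt groups are the bounded
L-groups of $\qq$ over $\rr^n$. The $n$-dimensional group is isomorphic to
$W(\qq)$; see \cite{lower} and \cite[Appendix C]{ranicki}. (The negative
K-groups of $\qq$ vanish, so it does not matter whether one uses dominated
or locally finite complexes.) Taking the signature of a rational form we
obtain an integer, the \emph{bounded signature}. The sign is chosen so
that $\rr^n$ itself has bounded signature $1$.

We quote the properties of the local index that we need.

\begin{theorem}[Quinn \cite{quinn83,quinn87}]
\label{quinn}
Each connected generalised $n$-manifold $N$ has an index $I(N)\in1+8\zz$
with the following properties.
\begin{enumerate}
\item The index is $1$ for manifolds, is multiplicative under products,
and is unchanged on passing to a non-empty connected open subset.
\item If $n\geq4$ then $N$ has a resolution if, and only if, $I(N)=1$.
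\item If $N$ is oriented and $g:N\to\rr^n$ is proper of degree one then
$I(N)$ is the bounded signature of the Poincar\'e complex of $N$, with
distances measured in $\rr^n$ by means of $g$.
\end{enumerate}
\end{theorem}

The third statement is the standard description of the index as a local
signature. The controlled Poincar\'e complex of $N$ defines a locally
finite L-homology class whose component in $H_n^{\mathrm{lf}}(N;L^0(\zz))$
is $I(N)$ times the fundamental class, and the bounded signature is the
image of this component under $g$. For accounts in this language see
\cite[\S25]{ranicki} and \cite{weinberger}.

To pass from sheaves to bounded complexes we use the following
observation. Here $\Gamma_Z$ denotes global sections supported in $Z$.

\begin{lemma}
\label{cells}
Let $\ob I$ be a flabby sheaf on a locally finite regular cell complex
$Y$. For each closed cell $Q$ choose a complement $M_Q$ to
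$\Gamma_{\partial Q}\ob I$ in $\Gamma_Q\ob I$. Then
$\Gamma_Z\ob I=\bigoplus_{Q\subset Z}M_Q$ for each finite subcomplex $Z$,
and so $\Gamma_c(Y;\ob I)=\bigoplus_QM_Q$.
\end{lemma}
\begin{proof}
For closed subsets we have $\Gamma_{Z\cap Z'}=\Gamma_Z\cap\Gamma_{Z'}$
and, by flabbiness, $\Gamma_{Z\cup Z'}=\Gamma_Z+\Gamma_{Z'}$. Now argue by
induction, removing a maximal cell from $Z$.
\end{proof}

\begin{proposition}
\label{sigma}
There is a homomorphism $\sigma:W_n(\rr^n)\to\zz$ such that
$\sigma(g_*[N]_W)=I(N)$ whenever $N$ is a connected oriented generalised
$n$-manifold and $g:N\to\rr^n$ is proper of degree one.
\end{proposition}
\begin{proof}
Flabby sheaves of vector spaces are injective, and every sheaf on $\rr^n$
has a finite flabby resolution \cite[Chapters II--III]{ks}. We may
therefore work in the homotopy category of bounded complexes $\ob I$ of
flabby sheaves. Apply Lemma \ref{cells} to the unit cubical subdivision of
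$\rr^n$, assigning each cube to its least vertex. This makes
\[
M=\Gamma_c(\rr^n;\ob I)
\]
a complex in $\mathbb B$. Maps of sheaves do not enlarge supports, so they
induce bounded maps, and we obtain a triangulated functor.

The dual $D\ob I$ is the flabby complex
$O\mapsto\Hom(\Gamma_c(O;\ob I),\qq)$. A functional on $M$ is a compactly
supported section of it exactly when it vanishes on all but finitely many
$M_a$. Thus $\Gamma_c(\rr^n;D\ob I)=M^*$. This identification is bounded
in both directions, since both decompositions record supports up to a
bounded error, and it takes $\ob I\to D^2\ob I$ to the evaluation map
$M\to M^{**}$. So our functor commutes with duality.

Suppose $\ob I$ is perfect. We show that $M$ is dominated by constructing
a bounded chain map $\phi\simeq\mathrm{id}$ of finite rank on each
$M^i_a$. Start with the identity, and suppose inductively that $\phi$ has
this property for $i>j$. Then $d\phi=\phi d$ has finite rank on $M^j_a$.
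For $m$ in its kernel, $\phi m$ is a cocycle supported in the open ball of
some radius $r$ about $a$, with $r$ independent of $a$. The classes of
these cocycles in the compactly supported cohomology of the ball of radius
$r+1$ span a finite-dimensional space. Hence, on a subspace of finite
codimension in $M^j_a$, we can write $\phi m=dhm$ with $h$ linear and $hm$
supported in the larger ball. Extend $h$ by zero on a complement, and
replace $\phi$ by $\phi-dh-hd$. This achieves the property in degree $j$
without altering higher degrees.

Now define $F^j_a\subset M^j_a$, by ascending induction on $j$, to be the
span of the $a$-components of $\phi(M^j)$ and $d(F^{j-1})$. Then $F$ is a
locally finite subcomplex through which $\phi$ factorises, so $M$ is
dominated.

It follows that our functor induces a map of Witt groups. Let $\sigma$ be
its composite with the bounded signature. Applied to
$\mathbf Rg_*\qq_N$ the functor gives the compactly supported cochains of
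$N$, with supports measured in $\rr^n$, paired by evaluating the cup
product on the fundamental class. This is the Poincar\'e complex in
Theorem \ref{quinn}(3).
\end{proof}

\subsection{Vanishing at infinity}

Compactify $\rr^n$ radially to a closed ball $B$, and let
$\jmath:\rr^n\to B$ be the inclusion.

\begin{definition}
A complex $\ob C$ on $\rr^n$ is \emph{negligible at infinity} if each open
neighbourhood $O\subset B$ of each point of $\partial B$ contains a
smaller one $O'$ such that
$H^*_c(O'\cap\rr^n;\ob C)\to H^*_c(O\cap\rr^n;\ob C)$ is zero.
\end{definition}

\begin{lemma}
\label{vanish}
If a self-dual perfect complex $\ob C$ on $\rr^n$ is negligible at
infinity then its Witt class is zero.
\end{lemma}
\begin{proof}
The hypothesis implies that $\jmath_!\ob C$ is perfect at points of
$\partial B$, and so on $B$. By self-duality the restrictions
$H^*(O\cap\rr^n;\ob C)\to H^*(O'\cap\rr^n;\ob C)$ are also zero. Hence
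$\mathbf R\jmath_*\ob C$ has zero stalks on $\partial B$, and
$\jmath_!\ob C\to\mathbf R\jmath_*\ob C$ is an isomorphism. Duality
exchanges these two extensions, so $\jmath_!\ob C$ is self-dual.

Let $q:B\to\rr^n\cup\{\infty\}$ collapse $\partial B$ to $\infty$. Since
$B$ is contractible, $q$ is homotopic to the constant map at $\infty$. By
Theorem \ref{htpy} the class $q_*[\jmath_!\ob C]$ is represented by a
complex supported at $\infty$. Its restriction to $\rr^n$, which is
$[\ob C]$, is therefore zero.
\end{proof}

\section{Acyclic covers}
\label{covers}

\subsection{Covers without second homology}

Let $U$ be a connected non-compact oriented generalised $3$-manifold with
fundamental group $\pi$. For a normal subgroup $P$ write $U_P$ for the
corresponding cover. Let $\mathcal N(U)$ be the set of those $P$ for which
$H_2(U_P;k)=0$ for every field $k$.

\begin{lemma}[Cf.\ Adams \cite{adams}]
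\label{adams}
\leavevmode
\begin{enumerate}
\item If $P\in\mathcal N(U)$, and $P'\subset P$ is normal in $\pi$ with
$P/P'$ torsion-free Abelian, then $P'\in\mathcal N(U)$.
\item The intersection of a non-empty chain in $\mathcal N(U)$ is in
$\mathcal N(U)$.
\item If $P\in\mathcal N(U)$ and $H_1(P;\qq)=0$ then $U_P$ is acyclic over
$\zz$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (\ref{top}) the chain complex of the universal cover is homotopy
equivalent to a complex $C_2\to C_1\to C_0$ of projective $\zz\pi$-modules
\cite{wall}. Allowing infinite rank, we may take them to be free. Thus
$P\in\mathcal N(U)$ exactly when
\[
d_P:k[\pi/P]\otimes_{\zz\pi}C_2\to k[\pi/P]\otimes_{\zz\pi}C_1
\]
is injective for every field $k$.

In (1), $d_{P'}$ is a map of free modules over the commutative domain
$k[P/P']$, and it becomes $d_P$ under the augmentation. Any finite set of
columns of its matrix has a maximal minor with non-zero augmentation. That
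minor is non-zero, so the columns are independent.

In (2), let $P$ be the intersection. A non-zero element of $\ker d_P$
involves finitely many cosets of $P$. These remain distinct modulo some
member $P'$ of the chain, giving a non-zero element of $\ker d_{P'}$,
which is impossible.

In (3), $H_2(U_P;\zz)$ is a subgroup of a free Abelian group and has rank
zero, so it vanishes. The group $H_1(U_P;\zz)$ has rank zero too. It is
torsion-free by the universal coefficient theorem, since
$H_2(U_P;\zz/p)=0$ for every prime $p$.
\end{proof}

\subsection{The complement of a circle}

\begin{lemma}
\label{circle}
Every non-empty generalised $3$-manifold has a connected non-compact
oriented open subset $U$ such that $H_2(U;\zz)\neq0$ and some
$P\in\mathcal N(U)$ has infinite cyclic quotient.
\end{lemma}
\begin{proof}
Choose a connected non-compact oriented open set $W_0$, and a connected
relatively compact open set $W_1\subset W_0$ whose inclusion is
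null-homotopic. As $W_1$ is arcwise connected and remains so on removing
any point, it contains a simple closed curve $\gamma$. Let
$r:V\to\gamma$ be a retraction from an open neighbourhood $V\subset W_1$.

The frontier of $V$ in $W_0$ is a non-empty compact subset of the
connected set $W_0-\gamma$. It is therefore contained in a compact
connected set $K\subset W_0-\gamma$. The closed subset
$Z=K\cup(W_0-V)$ of $W_0$ is non-compact. It is also connected, because an
open and closed subset of $Z$ missing $K$ would be open and closed in
$W_0$. Hence $H^0_c(Z;k)=0$ for every field $k$, and by (\ref{alex}) the
map
\[
H_2(V-K;k)\to H_2(W_0;k)
\]
is injective. But it factorises through $H_2(W_1;k)$, so it is zero. Thus
the component $W$ of $V-K$ containing $\gamma$ has $H_2(W;k)=0$.

Put $U=W-\gamma$. By (\ref{alex}) it is connected and $H^0(\gamma;\zz)$
injects into $H_2(U;\zz)$. Let $W'\to W$ be the infinite cyclic cover
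determined by $r$. Lemma \ref{adams}(1), applied to $W$, gives
$H_2(W';k)=0$. The preimage of $\gamma$ in $W'$ is a single properly
embedded line $\ell$, and $H^0_c(\ell;k)=0$. By (\ref{alex}) again,
$W'-\ell$ is connected and $H_2(W'-\ell;k)=0$. This is the required
infinite cyclic cover of $U$.
\end{proof}

Recall that a group is \emph{locally indicable} if each non-trivial
finitely generated subgroup surjects onto $\zz$. Such groups are
torsion-free, and the class is closed under subgroups, products and
extensions.

\begin{proposition}
\label{acyclic}
The set $U$ of Lemma \ref{circle} has a regular cover $\hU$, acyclic over
$\zz$, whose deck group $\Lambda$ is locally indicable but not locally
free.
\end{proposition}
\begin{proof}
Consider those $P\in\mathcal N(U)$ for which $\pi/P$ is locally indicable.
There is at least one. They are closed under intersections of chains, by
Lemma \ref{adams}(2) and because the quotient by an intersection embeds in
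the product of the quotients. By Zorn's lemma there is a minimal such $P$.
The kernel of $P\to H_1(P;\qq)$ is another, by Lemma \ref{adams}(1), and
so $H_1(P;\qq)=0$. Hence $\hU=U_P$ is acyclic.

It follows that $\Lambda=\pi/P$ has
$H_2(\Lambda;\zz)\cong H_2(U;\zz)\neq0$. Homology commutes with directed
unions, so $\Lambda$ is not locally free.
\end{proof}

\begin{example}
If $W$ is an open solid torus and $\gamma$ its core then
$U=T^2\times\rr$, $\hU=\rr^3$ and $\Lambda=\zz^2$. In general $\gamma$ may
be wild, and we do not claim that $\Lambda$ is finitely generated or that
$\hU$ is simply connected.
\end{example}

\section{Surface groups}
\label{surfaces}

Fix $\hU$ and $\Lambda$ as in Proposition \ref{acyclic}. For a subgroup
$G\subset\Lambda$ the quotient $N=G\backslash\hU$ is a connected
non-compact oriented generalised $3$-manifold. Since $\hU$ is acyclic, the
homology and cohomology of $N$ with coefficients in a $G$-module $A$ are
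those of $G$. Define the cohomology at infinity by
\[
H^j_\infty(A)=\colim_K H^j(N-K;A),
\]
where $K$ runs over compact subsets. By (\ref{pd}) the sequence relating
it to compactly supported cohomology becomes an exact sequence
\begin{equation}
\label{les}
\cdots\to H_{3-j}(G;A)\to H^j(G;A)\to H^j_\infty(A)\to
H_{2-j}(G;A)\to\cdots,
\end{equation}
natural in $A$. We refer to \cite[Chapter VIII]{brown} for the standard
facts about groups of type $FP$, those for which $\zz$ has a finite
resolution by finitely generated projective modules.

\subsection{Finiteness}

\begin{theorem}[Jaikin-Zapirain and L\'opez-\'Alvarez \cite{jla}]
\label{division}
The rational group algebra of a locally indicable group embeds in a
division ring.
\end{theorem}

\begin{proposition}
\label{fp}
Every finitely generated subgroup $G\subset\Lambda$ is of type $FP$ and
has cohomological dimension at most two.
\end{proposition}
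\begin{proof}
The bound on the dimension is (\ref{top}). We may suppose that $G$ is
non-trivial, and so infinite. Put $R=\zz G$. There is a resolution
\[
0\to L\to R^d\to R\to\zz\to0
\]
by right modules with $L$ projective, and we must show that $L$ is
finitely generated. Embed $R$ in a division ring $\kk$ by Theorem
\ref{division}.

We claim that $H^0_\infty(\kk)=0$. First, $H^0_\infty(R)=0$ by
(\ref{les}), since $H^0(G;R)=0$ and $H_2(G;R)=0$. Now let $s$ be a section
of the local system $\kk$ over $N-K$. A non-zero element of $\kk$ has
trivial stabiliser in $G$, so the covering $\hU\to N$ is trivial over each
component of $N-K$ on which $s\neq0$. Hence the local system $R$ has a
section with the same support as $s$. That section vanishes outside some
compact set, so $s$ does too. This proves the claim.

By (\ref{les}) the right $\kk$-vector space
\[
H_2(G;\kk)=\ker(L\otimes_R\kk\to\kk^d)
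\]
therefore embeds in $H^1(G;\kk)$, which has dimension at most $d$. Thus
$L\otimes_R\kk$ is spanned by finitely many elements of $L$. Write $L$ as
a summand of a free module $F$. These elements lie in the span $F_0$ of
finitely many basis vectors. Each of the remaining coordinate functions
vanishes on $L\otimes_R\kk$, and hence on $L$ because $R\subset\kk$. So
$L$ is contained in $F_0$, and is a retract of it.
\end{proof}

\subsection{Ends}

A finitely generated group $G$ is \emph{one-ended} if
$H^0(G;\zz G)=H^1(G;\zz G)=0$. For an end $\epsilon$ of $N$ we write
$H^*_\epsilon(A)$ for the colimit of the cohomology of its neighbourhoods.

\begin{proposition}
\label{ends}
Let $G\subset\Lambda$ be finitely generated and one-ended. Then
$N=G\backslash\hU$ has finitely many ends. For each end $\epsilon$:
\begin{enumerate}
\item the images in $G$ of the fundamental groups of its connected
neighbourhoods stabilise, at a subgroup $G_\epsilon$ defined up to
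conjugacy;
\item there is a natural isomorphism
$H^*_\epsilon(A)\cong H^*(G_\epsilon;A)$, under which
$H^*(G;A)\to H^*_\epsilon(A)$ is restriction to the subgroup;
\item $G_\epsilon$ is finitely generated and one-ended.
\end{enumerate}
Furthermore there is an exact sequence of right $G$-modules
\begin{equation}
\label{ses}
0\to H^2(G;\zz G)\to\bigoplus_\epsilon H^2(G_\epsilon;\zz G)\to\zz\to0
\end{equation}
in which the action on $\zz$ is trivial.
\end{proposition}
\begin{proof}
Put $R=\zz G$. As $G$ is of type $FP$, its homology and cohomology commute
with products and with filtered colimits of coefficient modules. By
(\ref{les}) and the five lemma so does $H^*_\infty$. Also
$H^0_\infty(\zz)$ is finitely generated.

Exhaust $N$ by compact sets $K_i\subset\operatorname{int}K_{i+1}$ such
that no component of $N-K_i$ is relatively compact. The number of
components is non-decreasing and is bounded by the rank of
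$H^0_\infty(\zz)$. We may therefore assume it is constant. So there are
finitely many ends, and $H^*_\infty=\bigoplus_\epsilon H^*_\epsilon$.

Fix an end $\epsilon$, given by components $T_1\supset T_2\supset\cdots$.
Choose nested components of their preimages in $\hU$, with stabilisers
$G_1\supset G_2\supset\cdots$. These are the images of the groups
$\pi_1T_i$, and
\[
H^0_\epsilon(A)=\bigcup_iA^{G_i}.
\]
The identity coset belongs to $H^0_\epsilon(\zz[G/G_m])$ for each $m$.
Since $H^0_\epsilon$ commutes with products, a single $G_i$ fixes all of
these cosets. Thus $G_i\subset G_m$ for all $m$, which proves (1).

Next write $\zz[G/G_\epsilon]$ as the filtered colimit of the modules
$\zz[G/G']$, with $G'\subset G_\epsilon$ finitely generated. The identity
coset is fixed by $G_\epsilon$, so it lifts to a $G_\epsilon$-fixed
element of some $\zz[G/G']$. After enlarging $G'$ this element is the
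identity coset. Hence $G_\epsilon=G'$ is finitely generated.

For (2), consider the injective modules $A=\Hom_\zz(R,J)$ with $J$
divisible. Every $G$-module embeds in one of these. A resolution of $\zz$
by finitely generated projectives shows that
\[
H_j(G;A)\cong\Hom_\zz(H^j(G;R),J),
\]
which is zero for $j\leq1$. Also $H^j(G;A)=0$ for $j\geq1$. By (\ref{les})
we have $H^j_\epsilon(A)=0$ for $j\geq1$. Thus $H^*_\epsilon$ is a
universal $\delta$-functor on $G$-modules. So is $H^*(G_\epsilon;-)$,
since restriction to a subgroup preserves injectives. The two agree in
degree zero, hence in all degrees. The two maps from $H^*(G;-)$ agree for
the same reason.

Finally take $A=R$ in (\ref{les}). The homology $H_*(G;R)$ is the trivial
module $\zz$ in degree zero, and $H^3(G;R)=0$. We obtain (\ref{ses}), and
also $H^0(G_\epsilon;R)=H^1(G_\epsilon;R)=0$. As $\zz G_\epsilon$ is a
summand of $R$, the group $G_\epsilon$ is one-ended.
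\end{proof}

\subsection{A homological bicollar}

\begin{theorem}
\label{collar}
There are a closed oriented surface $S$ of positive genus, a subgroup
$\Pi\subset\Lambda$ isomorphic to $\pi_1S$, and a $\Pi$-equivariant proper
map of degree one
\[
f=(p,t):\hU\to\tS\times\rr,
\]
where $\tS$ is the universal cover, with the following property. For each
$a>0$ there is $b>a$ such that the inclusions
\[
\{t>b\}\subset\{t>a\}\quad\text{and}\quad\{t<-b\}\subset\{t<-a\}
\]
of subsets of $\hU$ are zero on reduced rational homology.
\end{theorem}
\begin{proof}
The group $\Lambda$ has a finitely generated subgroup which is not free.
By Grushko's theorem it has one, $G$, which is neither cyclic nor a
non-trivial free product. Being torsion-free, $G$ is one-ended by
Stallings's theorem \cite{stallings}. Choose an end $\epsilon$ of
$G\backslash\hU$, with neighbourhoods $T_i$ as above, and put
$\Pi=G_\epsilon$. This group is finitely generated and one-ended, so
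Proposition \ref{ends} applies to $N=\Pi\backslash\hU$ as well.

For large $i$ the chosen component of the preimage of $T_i$ in $\hU$ has
stabiliser $\Pi$. Its image in $N$ therefore projects homeomorphically
onto $T_i$. The closure of $T_{i+1}$ lies in $T_i$, so the lift of
$T_{i+1}$ has compact frontier in $N$. Thus these lifts define an end
$\epsilon_+$ of $N$, whose group is the whole of $\Pi$.

Now consider (\ref{ses}) for $\Pi$. The $\epsilon_+$-component of the
first map is the identity, so
\[
\bigoplus_{\eta\neq\epsilon_+}H^2(\Pi_\eta;\zz\Pi)\cong\zz,
\]
where $\eta$ runs over the other ends of $N$. Each $\Pi_\eta$ is
one-ended, of type $FP$ and of dimension at most two. Hence
$H^2(\Pi_\eta;\zz\Pi_\eta)\neq0$, and $H^2(\Pi_\eta;\zz\Pi)$ is a direct
sum of $[\Pi:\Pi_\eta]$ copies of this group. But $\zz$ is indecomposable.
So there is exactly one other end $\epsilon_-$, its group is $\Pi$, and
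$H^2(\Pi;\zz\Pi)$ is the trivial module $\zz$. Therefore $\Pi$ is an
orientable Poincar\'e duality group of dimension two. By the theorem of
Eckmann, M\"uller and Linnell \cite{em,el}, every such group is the
fundamental group of a closed orientable surface $S$ of positive genus.

Choose a map $N\to S$ classifying the cover $\hU\to N$, and a proper map
$N\to\rr$ sending $\epsilon_\pm$ to $\pm\infty$. Together they give a
proper map $N\to S\times\rr$. It is an isomorphism on integral cohomology
and, by Proposition \ref{ends}(2), on cohomology at infinity. It is
therefore an isomorphism on compactly supported cohomology, and has degree
one for a suitable orientation of $S$. Let $f$ be its lift.

It remains to check the last property. Let $\widehat T_i\subset\hU$ be the
full preimages of a basic sequence of connected neighbourhoods of
$\epsilon_\pm$. They are connected, because the group of the end is $\Pi$.
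For any rational vector space $J$ and any $j\geq1$ we have
\[
\colim_i\Hom\big(H_j(\widehat T_i;\qq),J\big)
=H^j_{\epsilon_\pm}\big(\Hom_\zz(\zz\Pi,J)\big)=0.
\]
Take $J=H_j(\widehat T_i;\qq)$. Its identity map vanishes in the colimit,
which says that $H_j(\widehat T_{i'};\qq)\to H_j(\widehat T_i;\qq)$ is
zero for some $i'$. Only finitely many degrees $j$ occur, and the sets
$\widehat T_i$ and $\{\pm t>a\}$ are mutually cofinal.
\end{proof}

\section{The index in dimension three}
\label{index}

\subsection{The kernel complex}

Put $Y=\tS\times\rr$ and let $f:\hU\to Y$ be as in Theorem \ref{collar}.
Since $f$ has degree one, the form on $\mathbf Rf_*\qq_{\hU}$ pulls back
along $\qq_Y\to\mathbf Rf_*\qq_{\hU}$ to the standard non-degenerate form.
Hence there is an orthogonal splitting
\begin{equation}
\label{split}
\mathbf Rf_*\qq_{\hU}\cong\qq_Y\oplus\ob C
\end{equation}
with $\ob C$ perfect and self-dual of dimension $3$. By (\ref{pd}), for
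open $V\subset Y$ we have, naturally in $V$,
\begin{equation}
\label{kernel}
H^j_c(V;\ob C)\cong
\ker\big(H_{3-j}(f^{-1}V;\qq)\to H_{3-j}(V;\qq)\big).
\end{equation}
This kernel is contained in the reduced homology of $f^{-1}V$. We will
show that cocycles of $\ob C$ bound within sets of the following kind.

\begin{definition}
A family of subsets of $Y$ is \emph{admissible} if each member is
contained in a member of a family
\[
\{\,hA_l\times J_l : h\in\Pi,\ l\in\mathbb N\,\},
\]
where the $A_l\subset\tS$ are relatively compact open sets and the $J_l$
form a locally finite family of bounded open intervals.
\end{definition}

The \emph{star} of a set with respect to a family is its union with all
the members that it meets. The stars of the members of one admissible
family with respect to another form an admissible family, because $\Pi$
acts properly on $\tS$ and the intervals are locally finite.

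\begin{lemma}
\label{kill}
For each member $V$ of an admissible family one can choose open sets
$V'\subset V''$ containing $V$, such that
$H^*_c(V';\ob C)\to H^*_c(V'';\ob C)$ is zero and the sets $V''$ form an
admissible family.
\end{lemma}
\begin{proof}
By (\ref{kernel}) and the equivariance of $f$ it suffices to treat the
sets $V'=A_l\times J_l$. The reduced homology of $f^{-1}V'$ has
finite-dimensional image in that of the preimage of any neighbourhood of
the closure of $V'$. Since $\hU$ is acyclic, this image dies in the
preimage of some relatively compact box $A''_l\times J''_l$.

Let $a<b$ be as in Theorem \ref{collar}. If the closure of $J_l$ lies in
$(b,\infty)$ then we can take $J''_l\subset(a,\infty)$, and similarly at
the negative end. For each positive integer $a$ this applies to all but
finitely many $l$. Using for each $l$ the largest such $a$, if there is
one, we obtain a locally finite family of intervals $J''_l$.
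\end{proof}

\begin{lemma}
\label{contract}
Let $\ob I$ be a bounded complex of flabby sheaves representing $\ob C$.
There is an admissible family $\mathcal V$ such that each cocycle in
$\Gamma_c(Y;\ob I)$ is the coboundary of a compactly supported section
lying in the star of its support with respect to $\mathcal V$.
\end{lemma}
\begin{proof}
Give $Y$ the product of a $\Pi$-invariant triangulation of $\tS$ and the
integer subdivision of $\rr$. The closed cells form an admissible family.
Write $\Gamma_c(Y;\ob I)=\bigoplus_QM_Q$ as in Lemma \ref{cells}. We
construct a linear map $s$ with $ds+sd=\mathrm{id}$, and an admissible
family of sets $V(Q)$, such that $s(M_Q)$ is supported in $V(Q)$.
Initially let $V(Q)$ be the union of the cells meeting $Q$. These sets
will be enlarged finitely many times.

Suppose that $s$ has been defined, and satisfies $ds+sd=\mathrm{id}$, in
degrees above $j$. For $m\in M^j_Q$ the section $m-sdm$ is a cocycle
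supported in $\bigcup_{Q'\subset Q}V(Q')$. These unions form an admissible
family. By Lemma \ref{kill} we can enlarge them to a new admissible family
of sets $V(Q)$ in which the cocycles bound. Choosing primitives for $m$ in
a basis of $M^j_Q$ defines $s$ in degree $j$. The induction terminates
because $\ob I$ is bounded.

Let $\mathcal V$ be the final family. The components of a cocycle $z$
belong to faces $Q$ of cells meeting its support, and each corresponding
$V(Q)$ meets that support. As $z=dsz$, the result follows.
\end{proof}

\subsection{Choosing coordinates}

The members of $\mathcal V$ may become very wide towards the ends of
$\rr$. We compensate by compressing $\tS$.

\begin{lemma}
\label{coordinates}
For any admissible family $\mathcal V$ there is a homeomorphism
$g:Y\to\rr^3$ such that
\[
\diam g(V)\leq12+2\sqrt{|y|}\quad\text{for all $V\in\mathcal V$ and
$y\in g(V)$.}
\]
\end{lemma}
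\begin{proof}
Choose an increasing sequence $(a_m)_{m\in\zz}$, unbounded in both
directions, such that no $J_l$ contains two of its terms. Let
$v:\rr\to\rr$ be a homeomorphism with $v(a_m)=m$. Each $v(J_l)$ lies in
some interval $(m-1,m+1)$, and only finitely many lie in any one. So there
are compact sets $B_m\subset\tS$ such that each member of $\mathcal V$
lies in some $hB_m\times v^{-1}(m-1,m+1)$.

Identify $\tS$ with the open unit disc, using the Poincar\'e model if $S$
has genus at least two and the map $x\mapsto x/(1+|x|)$ if $S$ is a torus.
Then for any compact set and any $\delta>0$ only finitely many translates
have Euclidean diameter at least $\delta$. We can therefore choose radii
\[
r_0=0,\qquad r_1=\tfrac12<r_2<r_3<\cdots\to1
\]
with the following property for $k\geq1$: any set $hB_m$ with
$|m|\leq k^2$ which meets $\{|x|\geq r_{k+1}\}$ misses $\{|x|\leq r_k\}$
and has diameter less than $1/k$. Indeed, given $r_k$, only finitely many
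sets $hB_m$ with $|m|\leq k^2$ fail one of the last two conditions, and we
take $r_{k+1}$ large enough to enclose them.

Let $u:\tS\to\rr^2$ be a radial homeomorphism taking radius $r_k$ to
radius $k$. Given a non-empty set $E=hB_m$, let $k\geq-1$ be greatest such
that $E$ meets $\{|x|\geq r_{k+1}\}$. Then $|u|<k+2$ on $E$. If $k\leq0$
or $k^2<|m|$, it follows that $\diam u(E)\leq4+2\sqrt{|m|}$. Otherwise
$k<|u|<k+2$ on $E$, and $x/|x|$ varies by at most $2/k$ there, so that
\[
\diam u(E)\leq2+2(k+2)/k\leq8.
\]
Put $g=u\times v$. If $V\subset hB_m\times v^{-1}(m-1,m+1)$ then
$\diam g(V)\leq10+2\sqrt{|m|}$, and $|m|\leq|y|+1$ for all $y\in g(V)$.
\end{proof}

\begin{proposition}
\label{witt class}
There is a homeomorphism $g:Y\to\rr^3$ such that, with $\rr^3$ oriented by
means of $g$, we have $(gf)_*[\hU]_W=[\rr^3]_W$ in $W_3(\rr^3)$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{coordinates} to the family in Lemma \ref{contract}. A
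compactly supported cocycle of $g_*\ob I$ then bounds within the union of
the closed balls of radius $12+2\sqrt{|y|}$ about the points $y$ of its
support. When $y$ tends to a point of the sphere at infinity, the whole of
this ball tends to the same point. Hence $g_*\ob C$ is negligible at
infinity, and its Witt class is zero by Lemma \ref{vanish}. Now use
(\ref{split}).
\end{proof}

\subsection{The main theorem}

\begin{theorem}
\label{main}
Every connected generalised $3$-manifold $X$ has $I(X)=1$.
\end{theorem}
\begin{proof}
Construct $\hU$ from $X$ as in \S\ref{covers}. The two spaces have
homeomorphic non-empty open subsets, so they have the same index by
Theorem \ref{quinn}(1). Propositions \ref{sigma} and \ref{witt class} give
\[
I(\hU)=\sigma\big((gf)_*[\hU]_W\big)=\sigma\big([\rr^3]_W\big)
=I(\rr^3)=1.\qedhere
\]
\end{proof}

\begin{corollary}
\label{factor}
A space $X$ is a generalised $3$-manifold if, and only if, $X\times\rr^2$
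is a topological $5$-manifold. In this case $X\times\rr$ has a resolution.
\end{corollary}
\begin{proof}
If $X\times\rr^2$ is a $5$-manifold then its retract $X$ is an ENR, and it
has the local homology of $\rr^3$ by the K\"unneth formula.

Conversely, let $X$ be a generalised $3$-manifold, which we may assume
connected. By Theorems \ref{main} and \ref{quinn} both $X\times\rr$ and
$X\times\rr^2$ have resolutions. Daverman \cite{daverman} proved that the
product of $\rr^2$ with a generalised manifold of dimension at least three
has the disjoint discs property. By Edwards's theorem \cite{edwards}, a
resolvable generalised manifold of dimension at least five with this
property is a manifold; see \cite{dh} for dimension five.
\end{proof}

\begin{remark}
The dimension enters through the group theory. In \S\ref{covers} it makes
$H_2$ the top homology of an open set, so that its vanishing passes up a
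tower of covers. In \S\ref{surfaces} it makes $H_2$ dual to $H^1_c$, which
is controlled by finite generation, and it makes the groups of the ends
two-dimensional, so that they can be classified. The argument therefore
says nothing about the indices of generalised $4$-manifolds.
\end{remark}

\end{document}
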